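\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Convergence of Random Lotka--Volterra and Replicator Dynamics\\ up to the Critical Interaction Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
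\maketitle

\begin{abstract}
We study the $N$-species Lotka--Volterra and replicator equations with Gaussian interactions of variance $\sigma^2/N$ and reciprocal correlation $\gamma$. Non-rigorous calculations of Opper and Diederich and of Bunin predict convergence to equilibrium for $\sigma<\sigma_c=\sqrt2/(1+\gamma)$. The proofs known to us stop at $1/\sqrt{2(1+\gamma)}$, where the underlying game ceases to be monotone. For independent and negatively correlated interactions, $-1<\gamma\le0$, we prove the prediction on the whole range $\sigma<\sigma_c$. With probability tending to one, a trajectory started independently of the interactions converges as $t\to\infty$ to a stable equilibrium that has the predicted abundance distribution and does not depend on the starting point. For $\sigma>\sigma_c$, the mean abundance in the centered model exceeds every fixed bound. For $\gamma>0$ we obtain the stable equilibrium up to $\sigma_c$ and convergence on part of that range. The proof treats the system as mirror descent and shows that the game is strongly monotone about its equilibrium along the directions that the trajectory visits.
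\end{abstract}

\noindent\textbf{Keywords.} Monotone Game, Mirror Descent, Lotka--Volterra Equations, Replicator Dynamics, Random Matrices, Phase Transition

\section{Introduction}

Since the work of May \cite{May}, random interaction matrices have been the standard tool for asking when a large community settles down. The basic nonlinear model is the Lotka--Volterra system
\[
\dot x_i=x_i\Big(1-x_i+\sum_jA_{ij}x_j\Big),\qquad i=1,\dots,N,
\]
where the $A_{ij}$ are Gaussian with variance $\sigma^2/N$, and $A_{ij},A_{ji}$ have correlation $\gamma$. Statistical physics predicts that it reaches an equilibrium independent of the initial condition whenever
\[
\sigma<\sigma_c:=\frac{\sqrt2}{1+\gamma}.
\]

This system is continuous-time mirror descent in an $N$-player quadratic game. For such dynamics, Gao and Pavel \cite{GP} obtain convergence rates by measuring the monotonicity of the game in a geometry suited to the dynamics, and then differentiating a Bregman divergence along the trajectory. We use that approach on the random system. There are three obstacles.
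\begin{enumerate}
\item[(i)] The game is monotone only up to $\sigma_m:=1/\sqrt{2(1+\gamma)}$. For independent interactions this is half of $\sigma_c$.
\item[(ii)] A positive fraction of the species die out, and many others are close to extinction. There is no relaxation rate that is uniform in $N$.
\item[(iii)] Mean-field limits describe bounded time intervals, whereas convergence concerns $t\to\infty$ at fixed $N$.
\end{enumerate}

\emph{Literature review.} Opper and Diederich \cite{OD} found the transition for random replicator dynamics. Bunin \cite{Bunin} obtained the Lotka--Volterra phase diagram by the cavity method, and Galla \cite{Galla} derived it from a generating functional. These calculations assume a fixed point and test its stability under small perturbations. Ros et al.\ \cite{Ros} count equilibria by Kac--Rice and replica methods.

The rigorous results rest on the Volterra--Lyapunov criterion \cite{Goh,TA}. It gives a globally stable equilibrium for $\sigma<\sigma_m$ \cite{CEN,CMN}. In that range, the abundance distribution was identified by approximate message passing (AMP) by Akjouj, Hachem, Ma\"ida and Najim \cite{AHMN} for $\gamma=1$, and by Gueddari, Hachem and Najim \cite{GHN} for general $\gamma$. These are the closest earlier works. The survey \cite{Survey} compares the rigorous and predicted ranges. We know of no earlier convergence theorem for $\sigma_m<\sigma<\sigma_c$.

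We borrow several tools. Gaussian conditioning along an iteration is due to Bolthausen \cite{Bolthausen}; see also \cite{BM}. Its use for continuous-time flows through discretization appears in \cite{CCM}. Our fixed-point iteration is the large-$N$ form of the AMP iteration in \cite{AHMN,GHN}. The plan of locating an approximate solution by AMP and then proving a local stability property around it appears in \cite{Celentano}, for the TAP free energy. Our frequency-domain estimate is an integral quadratic constraint in the sense of \cite{MR}.

\emph{Contributions.} For every $\gamma\in(-1,1]$ and $\sigma<\sigma_c$, we construct an equilibrium with the predicted statistics and a basin of attraction whose size does not shrink with $N$ (Theorem~\ref{thm:local}). For $\gamma\le0$ and all $\sigma<\sigma_c$, we show that a trajectory started independently of $A$ converges to it, and that the time-averaged squared distance is $\mathcal O(1/t)$ uniformly in $N$ (Theorem~\ref{thm:main}). The value $\sigma_c$ cannot be increased (Theorem~\ref{thm:sharp}). The replicator equation and the model with nonzero mean interaction follow (Corollary~\ref{cor}). For $\gamma>0$, our convergence range extends beyond $\sigma_m$ but does not reach $\sigma_c$.

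The main new ingredient is the monotonicity inequality of Proposition~\ref{prop:key}. For $\gamma\le0$ its modulus is positive up to the predicted threshold, and it holds at any distance from the equilibrium.

\emph{Paper organization.} Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:dyn} describes the dynamics. Section~\ref{sec:mono} develops the monotonicity inequality, and Section~\ref{sec:conv} states the convergence results. Examples and conclusions are in Sections~\ref{sec:cases} and~\ref{sec:concl}. All proofs are in Section~\ref{sec:app}.

\section{Review of Notation and Preliminary Concepts}\label{sec:prelim}

\emph{Vectors.} We use the normalized quantities
\[
m(x)=\frac1N\sum_ix_i,\qquad \ip xy=\frac1N\sum_i\overline{x_i}\,y_i,\qquad \|x\|^2=\ip xx.
\]
Products and functions of vectors act coordinatewise, and $x=x_+-x_-$ with $x_\pm\ge0$. The vector $x_B$ equals $x$ on $B$ and zero elsewhere. For scalar random variables, $\ip\cdot\cdot$ and $\|\cdot\|$ refer to $L^2$, and $\|\cdot\|_p$ is the $L^p$ norm. ``With high probability'' (w.h.p.) means with probability tending to one as $N\to\infty$. Constants never depend on $N$.

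\emph{Bregman divergence.} For $a\ge0$ and $b>0$, let $\kl(a,b)=a\log(a/b)-a+b$. The Bregman divergence of the entropy is $D(x',x)=m(\kl(x',x))$. We use the elementary bounds
\begin{equation}\label{eq:kl}
\begin{gathered}
(a-b)^2\le2\max(a,b)\kl(a,b),\qquad b\le2\kl(a,b)+2a,\\
\kl(a,b)\le|a-b|\big(1+a+\mathbf 1_{a>0}|\log b|\big).
\end{gathered}
\end{equation}

\emph{Random interactions.} Fix $\sigma>0$ and $\gamma\in(-1,1]$. The matrix $A$ is centered Gaussian with
\[
\E A_{ij}A_{kl}=\frac{\sigma^2}N(\delta_{ik}\delta_{jl}+\gamma\delta_{il}\delta_{jk}).
\]
This is the elliptic ensemble, which is invariant under orthogonal conjugation. Put $L=I-A$ and $\ell=1+3\sigma$. Standard Gaussian norm bounds \cite{Versh} and a union bound give $\beta_1>0$ such that w.h.p.
\begin{equation}\label{eq:norm}
\|A\|\le3\sigma,\qquad\|L\|\le\ell,\qquad\|A_{BB}\|\le\tfrac12\quad\text{for all }|B|\le\beta_1N.
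\end{equation}
We use \eqref{eq:norm} without further comment.

\section{Dual-Space Population Dynamics}\label{sec:dyn}

Consider the game in which player $i$ chooses $x_i\ge0$ and the pseudo-gradient is $U(x)=1-Lx$. Mirror descent with the entropic regularizer is $\dot z=U(x)$, $x=e^z$, that is,
\begin{equation}\label{LV}
\dot x=x\,U(x).\tag{LV}
\end{equation}
By an \emph{equilibrium} we mean a Nash equilibrium, also called a saturated or uninvadable state. This is a vector $x^\star\ge0$ with $n^\star:=-U(x^\star)\ge0$ and $x^\star n^\star=0$. Along positive solutions, with $d=x-x^\star$,
\begin{equation}\label{eq:lyap}
\frac{\mathrm d}{\mathrm dt}\kl(x_i^\star,x_i)=d_iU_i(x)=-d_i(Ld)_i-n_i^\star x_i.
\end{equation}
The function $D(x^\star,x)$ is the Lyapunov function of \cite{GP} for this regularizer, and it is also Volterra's.

To describe the predicted equilibrium, let $g$ be standard normal with distribution function $\Phi$. For $\Delta\ge0$, put
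\[
\phi=\Phi(\Delta),\qquad w_1=\E(\Delta+g)_+=\Delta\phi+\Phi'(\Delta),\qquad w_2=\E(\Delta+g)_+^2=\phi+\Delta w_1.
\]

\begin{lemma}\label{lem:param}
If $\sigma<\sigma_c$, there is a unique $\Delta>0$ with $\sigma(w_2+\gamma\phi)=\sqrt{w_2}$. The numbers $u=\sigma\sqrt{w_2}$ and $s=\sigma\phi/\sqrt{w_2}$ satisfy
\[
u+\gamma s=1,\qquad0<s<u,\qquad(1+\gamma)\sigma\sqrt\phi<1.
\]
\end{lemma}

Whenever $\sigma<\sigma_c$, we take this value of $\Delta$.

\section{Monotonicity along Explored Directions}\label{sec:mono}

On a bounded time interval, a trajectory uses $A$ in only a few directions. We first describe the action of $A$ on directions chosen one at a time.

\begin{lemma}\label{lem:explore}
Let $\bq_1,\dots,\bq_K\in\mathbb R^N$ be orthonormal and chosen successively. One can attach a vector $\bg_k$ to each $\bq_k$ so that the following holds whenever each $\bq_k$ is a function of $\bg_1,\dots,\bg_{k-1}$. The $\bg_k$ are independent standard Gaussian vectors, and
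\begin{equation}\label{eq:rep}
A\bq_k=\sigma\bg_k+\gamma\sigma\sum_{j<k}\ip{\bq_k}{\bg_j}\bq_j+\sigma\sum_{j\le k}(c_{jk}-1)\ip{\bq_j}{\bg_k}\bq_j,
\end{equation}
where $c_{jk}=\sqrt{1-\gamma^2}$ for $j<k$, and $c_{kk}=\sqrt{1+\gamma}$.
\end{lemma}

We call such a sequence an \emph{exploration}. By \eqref{eq:rep}, the choice of $\bq_k$ may use $A\bq_1,\dots,A\bq_{k-1}$. The large-$N$ counterpart is the following.

\begin{definition}
Let $\zeta,g_1,g_2,\dots$ be independent, with $\zeta\in[1/\Lambda,\Lambda]$ and each $g_k$ standard normal. A \emph{Gaussian model} is a finite or infinite orthonormal sequence $q_k=q_k(\zeta,g_1,\dots,g_{k-1})$ of continuous functions of at most linear growth. On its closed span $\cH$, define
\[
Wq_k=g_k,\qquad W^*f=\sum_k\E[fg_k]\,q_k,\qquad\cA=\sigma(W+\gamma W^*).
\]
\end{definition}

The variables $Wf$ are jointly Gaussian with covariances $\ip f{f'}$. A continuous function of $(\zeta,g_1,\dots,g_K)$ of linear growth can be \emph{adjoined} to a model of length $K$ by Gram--Schmidt. This does not change $\cA$ on the previous span.

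Let $x(0)\in[1/\Lambda,\Lambda]^N$ be deterministic. Our convergence results may be proved along subsequences, so we assume that the empirical law of $x(0)$ converges to the law of $\zeta$. Write $[f]$ for the vector obtained by applying $f$ coordinatewise to $(x(0),\bg_1,\bg_2,\dots)$.

\begin{lemma}\label{lem:transfer}
Every finite Gaussian model has an exploration for which $\|A[f]-[\cA f]\|\to0$ in probability for each $f\in\cH$. Also $m([f])\to\E f$ in probability for each continuous $f$ of polynomial growth. Extending the model extends the exploration.
\end{lemma}

\begin{lemma}\label{lem:fixed}
Let $\Delta>0$. Adjoin successively $y^0=1$ and $y^{k+1}=(\Delta+Wy^k)_+/\sqrt{w_2}$, possibly with other functions in between. Then $\|y^k-y\|\le C(\phi/w_2)^{k/2}$, where $C$ depends only on $\Delta$, and the limit satisfies
\[
\|y\|=1,\qquad y=\frac{(\Delta+Wy)_+}{\sqrt{w_2}},\qquad W^*y=\frac{\phi}{\sqrt{w_2}}\,y.
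\]
\end{lemma}

For $\sigma<\sigma_c$, set
\[
\bar x=\frac y{\sigma\Delta},\qquad\bar h=1+\frac{Wy}\Delta,\qquad h^k=1+\frac{Wy^k}\Delta,\qquad\mathcal U(x)=1-x+\cA x.
\]
Then $\bar x=\bar h_+/u$ and $\bar h=1+\sigma W\bar x$.

\begin{proposition}\label{prop:key}
Let $\sigma<\sigma_c$. Then $\mathcal U(\bar x)=-\bar h_-$, and every nonnegative $x\in\cH$ satisfies
\begin{equation}\label{eq:key}
\ip{x-\bar x}{\mathcal U(x)}\le-\eta\|x-\bar x\|^2,\qquad
\eta=\begin{cases}\frac12(1-\gamma)(u-s),&\gamma\le0,\\[2pt]\frac12\big(u-(1+\gamma^2)s\big),&\gamma>0.\end{cases}
\end{equation}
In particular, $\eta>0$ when $\gamma\le0$.
\end{proposition}

The next result lets us apply \eqref{eq:key} to the true trajectory. It holds for every $\sigma$. Given $T>0$ and $M>\Lambda$, let $T_M$ be the smaller of $T$ and the first time at which $m(x(t))=M$.

\begin{proposition}\label{prop:track}
There is $C=C(\sigma,\gamma,\Lambda,M,T)$ with the following property. For every $\varepsilon>0$, one can choose $\tau>0$ and adjoin to any finite Gaussian model nonnegative functions $x_0,\dots,x_K$ with $\|x_k\|\le C$, so that w.h.p.\ $T_M<(K+1)\tau$ and
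\[
\int_0^{T_M}\big\|x(t)-[x_{\lfloor t/\tau\rfloor}]\big\|^2\,\mathrm dt\le\varepsilon.
\]
\end{proposition}

\begin{remark}
The vector field of \eqref{LV} has no Lipschitz constant that is uniform in $N$. In its place we use hypo-monotonicity relative to the entropy, a notion from \cite{GP}. It holds with a constant independent of $N$ on states of bounded mean; see \eqref{eq:hypo}.
\end{remark}

\section{Convergence up to the Critical Strength}\label{sec:conv}

\subsection{The Equilibrium and Its Basin}

To control all times, we need an inequality that holds for every vector. Fix $k$, and put
\[
\hat h=[h^k],\qquad\hat x=\hat h_+/u,\qquad S=\{i:\hat h_i>0\},\qquad B_\delta=\{i:|\hat h_i|\notin[\delta,1/\delta]\}.
\]
Given a set $B\supseteq B_\delta$ of exceptional species, let $R=S\setminus B$ and $X=(S\cup B)^c$. These are the species that clearly survive and clearly die out.

\begin{proposition}\label{prop:freq}
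Let $\sigma<\sigma_c$. There are $\beta,\delta,\kappa,C>0$, depending only on $\sigma$ and $\gamma$, such that the following holds w.h.p.\ for each fixed $k$. We have $|B_\delta|\le\beta N/4$. Moreover, for all $B\supseteq B_\delta$ with $|B|\le\beta N$, all $\lambda\in\mathbb C$ with $\re\lambda\ge0$, and all $v\in\mathbb C^N$,
\begin{equation}\label{eq:freq}
\kappa\|v\|^2\le\re\ip{v_B}{Lv}+C\|(Lv+\lambda v/\hat x)_R\|^2+C\|v_X\|^2.
\end{equation}
\end{proposition}

\begin{theorem}\label{thm:local}
Let $\gamma\in(-1,1]$ and $\sigma<\sigma_c$. There are constants $v_0,C>0$ and a random vector $x^\star$ with the following properties.
\begin{enumerate}
\item[(i)] W.h.p., $x^\star$ is an equilibrium. Its empirical law converges in probability, in the quadratic Wasserstein distance, to the law of $(\Delta+g)_+/(\sigma\Delta\sqrt{w_2})$. Its fraction of positive coordinates converges in probability to $\phi$.
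\item[(ii)] W.h.p., every positive solution of \eqref{LV} with $D(x^\star,x(0))\le v_0$ exists for all time, converges to $x^\star$, and satisfies
\[
\sup_{t\ge0}D(x^\star,x(t))+\int_0^\infty\|x(t)-x^\star\|^2\,\mathrm dt\le C\,D(x^\star,x(0)).
\]
\end{enumerate}
\end{theorem}

\subsection{Convergence from Independent Initial Conditions}

\begin{theorem}\label{thm:main}
Let $-1<\gamma\le0$ and $\sigma<\sigma_c$. For every $\Lambda\ge1$ there is $C$ such that, for any deterministic initial conditions $x(0)\in[1/\Lambda,\Lambda]^N$, w.h.p.\ the solution of \eqref{LV} exists for all time and
\[
\lim_{t\to\infty}x(t)=x^\star,\qquad\sup_{t\ge0}m(x(t))\le C,\qquad\int_0^\infty\|x(t)-x^\star\|^2\,\mathrm dt\le C.
\]
Here $x^\star$ is the equilibrium of Theorem~\ref{thm:local}, which does not depend on $x(0)$. The same holds for $\gamma>0$ if $\sigma<\sigma_c$ and $w_2>(1+\gamma^2)\phi$.
\end{theorem}

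\begin{theorem}\label{thm:sharp}
Let $-1<\gamma\le0$ and $\sigma>\sigma_c$. For all $M>\Lambda\ge1$ there is $T$ such that, for any deterministic $x(0)\in[1/\Lambda,\Lambda]^N$, w.h.p.\ $m(x(t))$ reaches $M$ before time $T$.
\end{theorem}

\begin{remark}
The sequence of initial conditions is arbitrary, so the failure probabilities tend to zero uniformly over $[1/\Lambda,\Lambda]^N$. Random initial conditions in this box that are independent of $A$ are therefore covered. We do not claim that $x^\star$ attracts initial conditions that are chosen with knowledge of $A$ and lie outside the basin of Theorem~\ref{thm:local}.
\end{remark}

\begin{corollary}\label{cor}
Under the hypotheses of Theorem~\ref{thm:main}, let $\bar m=w_1/(\sigma\Delta\sqrt{w_2})$ and fix $\mu\in\mathbb R$. The following hold w.h.p.
\begin{enumerate}
\item[(i)] The replicator equation $\dot p=p(-Lp+\ip p{Lp})$ with $p(0)=x(0)/m(x(0))$ converges to $x^\star/m(x^\star)$.
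\item[(ii)] The system $\dot x=x(1-x+Ax-\mu\,m(x))$ converges to $x^\star/(1+\mu\,m(x^\star))$ if $\mu>-1/\bar m$. It blows up in finite time if $\mu<-1/\bar m$.
\end{enumerate}
\end{corollary}

\section{Case Studies}\label{sec:cases}

The numbers below are rounded evaluations of the formulas above.

\begin{example}[Independent interactions]
For $\gamma=0$, the convergence range grows from $\sigma<1/\sqrt2$ to $\sigma<\sqrt2$. Here $\sigma=w_2^{-1/2}$ and $\eta=(1-\sigma^2\phi)/2$, so $\eta>0$ is exactly the linear stability criterion of the cavity method. The game is non-monotone in every row of the table.
\[
\begin{array}{c|c|c|c}
\Delta&\sigma&\text{surviving fraction }\phi&\text{mean abundance }\bar m\\\hline
1&0.72&0.84&1.08\\
0.5&0.98&0.69&1.40\\
0.1&1.31&0.54&4.51
\end{array}
\]
\end{example}

\begin{example}[Predator--prey correlations]
For $\gamma=-1/2$, the range grows from $\sigma<1$ to $\sigma<2\sqrt2$. In general $\sigma_c/\sigma_m=2/\sqrt{1+\gamma}$, which is unbounded as $\gamma\downarrow-1$.
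\end{example}

\begin{example}[Symmetric interactions]
For $\gamma=1$ the game has a potential, which is concave for $\sigma<1/2$. Theorem~\ref{thm:local} applies up to $\sigma_c=1/\sqrt2$. Theorem~\ref{thm:main} applies while $w_2>2\phi$, that is, up to $\sigma\approx0.527$.
\end{example}

\section{Conclusions}\label{sec:concl}

For $\gamma\le0$, we have proved that random Lotka--Volterra and replicator dynamics converge throughout the predicted range $\sigma<\sigma_c$. The Bregman method remains effective there because monotonicity is needed only along the directions that the dynamics explore.

Three questions remain open. For $\gamma>0$, we have not shown that independent initial conditions reach the stable equilibrium all the way up to $\sigma_c$. Our proofs use Gaussian entries. Finally, we do not describe the persistent fluctuations predicted for $\sigma>\sigma_c$ when the mean competition $\mu$ is large.

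\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:param}]
The function $F(\Delta)=(w_2+\gamma\phi)/\sqrt{w_2}$ satisfies $F(0)=1/\sigma_c$ and $F(\infty)=\infty$. Since $w_2'=2w_1$,
\[
w_2^{3/2}F'=w_1w_2+\gamma\big(\Delta\Phi'(\Delta)w_1-\Delta\phi^2\big).
\]
Both terms in parentheses lie in $[0,w_1w_2)$, so $F'>0$. Hence $F(\Delta)=1/\sigma$ has a unique positive solution, and this equation reads $u+\gamma s=1$. We have $s<u$ because $\phi<w_2$. Finally, $\sigma^2\phi=us$ gives
\[
1-(1+\gamma)\sigma\sqrt\phi=(\sqrt u-\sqrt s)(\sqrt u-\gamma\sqrt s)>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:explore}]
We use induction on $k$. Given the past, $\bq_1,\dots,\bq_k$ are fixed, and $A$ has its original law conditioned on the values of $A\bq_1,\dots,A\bq_{k-1}$. Complete the $\bq_j$ to an orthonormal basis, and set $c_{jk}=1$ for $j>k$.

By orthogonal invariance, the numbers $\ip{\bq_j}{A\bq_k}$, $1\le j\le N$, are conditionally independent Gaussians with variances $\sigma^2c_{jk}^2/N$. Their means are zero for $j\ge k$. For $j<k$ the mean is $\gamma\ip{\bq_k}{A\bq_j}=\gamma\sigma\ip{\bq_k}{\bg_j}$.

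Define $\ip{\bq_j}{\bg_k}$ by subtracting the mean and dividing by $\sigma c_{jk}$. If $c_{jk}=0$, use an independent $\mathcal N(0,1/N)$ variable instead. Then $\bg_k$ is standard Gaussian given the past, and \eqref{eq:rep} holds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Obtain $\bq_k$ by orthonormalizing $[q_k]$ against $\bq_1,\dots,\bq_{k-1}$. Here and later, if a vector already lies in the explored span, we take a new direction by a fixed rule. The $\bg_k$ have independent standard normal entries, so the law of large numbers gives $m([f])\to\E f$.

In particular, $\|\bq_k-[q_k]\|\to0$ and $\ip{\bq_k}{\bg_j}\to\E q_kg_j$. The latter limit vanishes for $j\ge k$. Substituting in \eqref{eq:rep} proves the claim for $f=q_k$, and linearity gives the rest.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
By induction $\|y^k\|=1$. Thus $a=\Delta+Wy^k$ and $a'=\Delta+Wy^{k-1}$ are both $\mathcal N(\Delta,1)$. Gaussian integration by parts gives
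\[
\E(a_+-a'_+)^2\le\E(a_+-a'_+)(a-a')=\phi\,\E(a-a')^2.
\]
Hence $\|y^{k+1}-y^k\|^2\le(\phi/w_2)\|y^k-y^{k-1}\|^2$, where $\phi<w_2$. The iterates therefore converge geometrically to a fixed point. For $v\in\cH$, another integration by parts gives $\E[y\,Wv]=(\phi/\sqrt{w_2})\ip yv$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We have $\sigma W^*\bar x=s\bar x$ and $\bar h=u\bar x-\bar h_-$. Hence
\[
\mathcal U(\bar x)=\bar h-(1-\gamma s)\bar x=-\bar h_-.
\]
With $d=x-\bar x$, it follows that
\begin{equation}\label{eq:expand}
\ip d{\mathcal U(x)}=-\|d\|^2-\ip{\bar h_-}x+(1+\gamma)\sigma\ip d{Wd}.
\end{equation}

Let $\Psi(q)=\E(1+\sigma\sqrt q\,g)_+^2$. Its derivative $\sigma^2\Phi(1/(\sigma\sqrt q))$ is decreasing, so $\Psi$ is concave. At $q=\|\bar x\|^2$ we have $\Psi=u^2\|\bar x\|^2$ and $\Psi'=\sigma^2\phi=us$.

For $a>0$, put $h=1+\sigma W(\bar x+ad)$. Using $x\ge0$, Young's inequality and the tangent line of $\Psi$,
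\[
\ip xh\le\frac u2\|x\|^2+\frac{\Psi(\|\bar x+ad\|^2)}{2u}
\le\frac u2\big(\|x\|^2+\|\bar x\|^2\big)+as\ip{\bar x}d+\frac{a^2s}2\|d\|^2.
\]
On the other hand,
\[
\ip xh=u\ip x{\bar x}-\ip{\bar h_-}x+a\sigma\ip d{Wd}+as\ip{\bar x}d.
\]
Comparing the two displays,
\begin{equation}\label{eq:a}
a\sigma\ip d{Wd}-\ip{\bar h_-}x\le\tfrac12(u+a^2s)\|d\|^2.
\end{equation}

If $\gamma\le0$, take $a=1$ and multiply \eqref{eq:a} by $1+\gamma\in(0,1]$. Since $\ip{\bar h_-}x\ge0$, equation \eqref{eq:expand} gives the modulus $1-\frac12(1+\gamma)(u+s)$. If $\gamma>0$, take $a=1+\gamma$, which gives the modulus $1-\frac12(u+(1+\gamma)^2s)$. Substituting $1=u+\gamma s$ yields the stated values of $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:track}]
Constants may depend on $\sigma,\gamma,\Lambda,M,T$, but not on the step $\tau\le1$.

\emph{Step 1: a scheme in the Gaussian model.} Let $\tilde x(0)=x_0=\zeta$. Having adjoined $x_k$, define
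\[
b_k=1+\cA x_k,\qquad\dot{\tilde x}=\tilde x(b_k-\tilde x)\ \text{ on }[k\tau,(k+1)\tau],\qquad x_{k+1}=\frac1\tau\int_{k\tau}^{(k+1)\tau}\tilde x\,\mathrm dt.
\]
Stop at $T'$, the smaller of $T$ and the first time at which $\E\tilde x=2M$. Put $K=\lfloor T'/\tau\rfloor$. Since $0<\tilde x\le\max(\Lambda,\max_kb_k)$, all these functions have linear growth.

Let $\xi_j=\sigma Wx_j$. By induction and Gaussian integration by parts, $x_k$ is a smooth function of $(\zeta,\xi_0,\dots,\xi_{k-1})$, and
\begin{equation}\label{eq:memory}
b_k=1+\xi_k+\gamma\sigma^2\sum_{j<k}r_{kj}x_j,\qquad r_{kj}=\E\frac{\partial x_k}{\partial\xi_j}.
\end{equation}

\emph{Step 2: $|r_{kj}|\le C\tau$.} Fix $j$, write $\partial=\partial/\partial\xi_j$, and put $Y_k=\tau\sum_{l<k}|\partial b_l|$. On the $l$th interval,
\[
\frac{\mathrm d}{\mathrm dt}|\partial\log\tilde x|\le|\partial b_l|-|\partial\tilde x|.
\]
Integration gives $\tau\sum_{i\le k}|\partial x_i|\le Y_k$ and $|\partial x_k|\le x_kY_k$.

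Let $c=2M\sigma^2$, and define the nondecreasing sequence
\[
a_1=1,\qquad a_{n+1}=1+c\tau\sum_{i=1}^{n-1}a_ia_{n-i}.
\]
We claim that $Y_k\le\tau a_{k-j}$ and $|r_{kj}|\le2M\tau a_{k-j}$ for $j<k\le K$. The second bound follows from the first, since $\E x_k\le2M$. The first follows by induction on $k$, simultaneously for all $j$. Indeed, $Y_k=0$ for $k\le j$, and \eqref{eq:memory} gives
\[
Y_{k+1}\le\tau+c\tau\sum_{n\ge1}a_n\,\tau\sum_{i\le k-n}|\partial x_i|
\le\tau+c\tau\sum_{n=1}^{k-j-1}a_nY_{k-n}\le\tau a_{k-j+1}.
\]

To bound $a_n$, put $\omega=(1+4c\tau)^{-1}$ and $P_n=\sum_{i\le n}a_i\omega^i$. Then $P_{n+1}\le(4c\tau)^{-1}+c\tau P_n^2$, so $P_n\le(2c\tau)^{-1}$ for all $n$. By monotonicity, $a_n\omega^n/(1-\omega)\le(2c\tau)^{-1}$. Hence $a_n\le2e^{4cn\tau}$, as required.

\emph{Step 3: moments.} Let $b(t)=b_{\lfloor t/\tau\rfloor}$. Solving the logistic equation gives
\[
\int_0^t\tilde x=\log\Big(1+\zeta\int_0^te^{\int_0^{t'}b}\,\mathrm dt'\Big)\le C+\int_0^t|b|.
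\]
With \eqref{eq:memory} and Step 2, this yields $|b_k|\le C+|\xi_k|+C\tau\sum_{j<k}|b_j|$. The $\xi_j$ are Gaussian, so Gronwall's inequality gives
\[
\|b(t)\|_p\le C\sqrt p\,(1+H(t))\quad(p\ge2),\qquad H(t)=\max_{t'\le t}\|\tilde x(t')\|.
\]
By H\"older's inequality,
\begin{equation}\label{eq:moment}
\frac{\mathrm d}{\mathrm dt}\E\tilde x^p\le p\|\tilde x\|_{p+1}^p\big(\|b\|_{p+1}-\|\tilde x\|_{p+1}\big),
\qquad\|\tilde x\|_3\ge\frac{\|\tilde x\|^{4/3}}{(2M)^{1/3}}.
\end{equation}
Taking $p=2$, we see that $\|\tilde x(t)\|$ decreases whenever it equals $H(t)$ and exceeds a large constant. Thus $H\le C$. The first inequality in \eqref{eq:moment} now gives $\|b\|_p+\|\tilde x\|_p\le C\sqrt p$ for all $p\ge2$. Consequently, for $t\le T'$ and $\theta\ge1$,
\begin{equation}\label{eq:tails}
\|\tilde x(t)-x_{\lfloor t/\tau\rfloor}\|\le C\tau,\qquad\|(b-\theta)_+(1+\tilde x)\|\le Ce^{-\theta^2/C}.
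\end{equation}

\emph{Step 4: comparison at finite $N$.} From now on, $\tilde x$ and $b$ denote the vectors $[\tilde x]$ and $[b]$. For fixed $\tau$ and $\theta$, the bounds \eqref{eq:tails} hold w.h.p.\ for these vectors after enlarging $C$. They hold uniformly in $t$, because $\tilde x$ and its time derivative have polynomial envelopes. By Lemma~\ref{lem:transfer}, w.h.p.
\[
b-\tilde x=U(\tilde x)+e,\qquad\sup_{t\le T'}\|e(t)\|\le C\tau.
\]

Let $t\le\min(T',T_M)$ and $v=x-\tilde x$. W.h.p.\ $m(x+\tilde x)\le4M$, so the set $B=\{i:x_i+\tilde x_i>4M/\beta_1\}$ has at most $\beta_1N$ elements. By \eqref{eq:norm} and \eqref{eq:kl},
\begin{equation}\label{eq:hypo}
\ip v{U(x)-U(\tilde x)}\le-\tfrac12\|v\|^2+6\sigma\|v\|\|v_{B^c}\|\le-\tfrac14\|v\|^2+C\,D(\tilde x,x).
\end{equation}
Direct differentiation gives
\[
\frac{\mathrm d}{\mathrm dt}D(\tilde x,x)=\ip{b-\tilde x}{\kl(\tilde x,x)}+\ip v{U(x)-U(\tilde x)-e}.
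\]
Since $\kl(\tilde x,x)\le|v|+\tilde x|\log(x/\tilde x)|$, the first term is at most
\[
\theta D(\tilde x,x)+Ce^{-\theta^2/C}\big(\|v\|+\|\log(x/\tilde x)\|\big).
\]

Put $Z(t)=D(\tilde x,x)+\frac18\int_0^t\|v\|^2$. The derivative of $\log(x/\tilde x)$ is $-Lv-e$, so $\|\log(x/\tilde x)\|^2\le C(Z+\tau^2)$. Combining these estimates with Young's inequality,
\[
\dot Z\le(\theta+C)Z+C\big(\tau^2+e^{-\theta^2/C}\big),\qquad Z(0)=0.
\]
Hence $Z\le Ce^{\theta T}(\tau^2+e^{-\theta^2/C})$. This is arbitrarily small if we choose $\theta$ large and then $\tau$ small.

If $T'<T_M$, then at time $T'$ we have $m(\tilde x)=2M+o(1)$ and $m(x)\le M$. Jensen's inequality bounds $D(\tilde x,x)$ below by a positive constant, contradicting the smallness of $Z$. So $T_M\le T'$ w.h.p. The bound on $Z$ and \eqref{eq:tails} complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:freq}]
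\emph{Step 1: long explorations.} We first show that there are $\kappa_0,\beta_0,c_0\in(0,1)$, depending only on $\sigma$ and $\gamma$, with the following property. Fix a deterministic $B$ with $|B|\le\beta_0N$, and an exploration of length $K\le\beta_0N$ that extends the one defining $\hat h$. Then, with probability at least $1-Ce^{-c_0N}$,
\begin{equation}\label{eq:cone}
\re\ip v{Lv}\ge\kappa_0\|v\|^2\quad\text{for all $v$ in its complex span that vanish outside }S\cup B.
\end{equation}

It suffices to treat real $v=\sum_ja_j\bq_j$. Put $\mathbf Wv=\sum_ja_j\bg_j$. By \eqref{eq:rep},
\[
\ip v{Av}=(1+\gamma)\sigma\ip v{\mathbf Wv}+\sigma\sum_{j\le l}(c_{jl}-1-\gamma)\ip{\bq_j}{\bg_l}a_ja_l.
\]
We use three facts.
\begin{itemize}
\item The variables $\ip{\bq_j}{\bg_l}$, $j\le l$, are independent $\mathcal N(0,1/N)$.
\item The rows $(\bg_{1,i},\dots,\bg_{K,i})$ with $i\in B$ form a standard Gaussian matrix.
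\item The set $S$ has the form $\{i:\sum_j\nu_j\bg_{j,i}>-\Delta\}$ for a deterministic unit vector $\nu$. So the rows $\mathbf 1_{i\in S}(\bg_{1,i},\dots,\bg_{K,i})$ are independent and uniformly sub-Gaussian, with second-moment matrix $\phi I-\Delta\Phi'(\Delta)\nu\nu^\top\preceq\phi I$.
\end{itemize}
For $N$ such rows in $\mathbb R^K$, with $K\le N$, the empirical second-moment matrix is within $C\sqrt{K/N}+t$ of its mean with probability at least $1-2e^{-cNt^2}$, for $0<t\le1$ \cite[Theorem 5.39 and Remark 5.40]{Versh}. The first two facts are handled by the Gaussian norm bound.

Thus, for any $\varepsilon>0$ and small enough $\beta_0$, the following hold for all $v$ outside an event of exponentially small probability. The double sum is at most $\varepsilon\|v\|^2$, and
\[
\|(\mathbf Wv)_B\|\le\varepsilon\|v\|,\qquad\|(\mathbf Wv)_S\|\le(\sqrt\phi+\varepsilon)\|v\|.
\]
Since $(1+\gamma)\sigma\sqrt\phi<1$, this proves \eqref{eq:cone}.

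\emph{Step 2: an operator bound.} Fix $B$ and $\lambda$, and put
\[
\alpha=\frac{\kappa_0}{\ell^2},\qquad\Gamma=\diag\Big(\mathbf 1_R\,\frac{\hat x}{\hat x+\alpha\lambda}\Big),\qquad Q=\Gamma(I-\alpha L).
\]
Then $\|\Gamma\|\le1$, $\|Q\|\le2$, and the range of $Q$ is supported in $R$. If $v$ satisfies the inequality in \eqref{eq:cone}, then $\|Qv\|\le r\|v\|$, where $r=(1-\kappa_0^2/\ell^2)^{1/2}<1$.

Choose $J$ so that $\sqrt n\,r^J\le\frac12$, where $n=\lceil4(J+1)/\beta_0\rceil$. Split the coordinates into $n$ deterministic blocks of nearly equal size. For each block separately, explore the real and imaginary parts of $Q^je_i$, for $0\le j\le J$ and the indices $i\in R$ in that block. Each vector is computable from the preceding ones, and the length is at most $\beta_0N$ for large $N$. Pad the exploration to a deterministic length if necessary.

On the events \eqref{eq:cone}, we have $\|Q^Jv\|\le r^J\|v\|$ for $v$ supported in the intersection of $R$ with one block. Summing over the blocks gives $\|Q^Jv\|\le\frac12\|v\|$ for all $v$ supported in $R$. Therefore
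\[
\|Q^j\|\le C2^{-j/J},\qquad\|(I-Q)^{-1}\|\le C_1,
\]
with constants depending only on $\sigma$ and $\gamma$.

\emph{Step 3: choice of constants.} Let $\varepsilon>0$ be small in terms of $\kappa_0$ and $\ell$. Choose $J'$ so that the bound in Step 2 gives $\sum_{j>J'}\|Q^j\|\le\varepsilon$. Choose $\beta\le\beta_0/(4J'+4)$ so small that at most $e^{c_0N/2}$ sets have $|B|\le\beta N$. For such a set, also apply Step 1 to the exploration of the real and imaginary parts of $Q^je_i$, for $i\in B$ and $0\le j\le J'$.

Next choose $\delta$ with $\mathbb P(|1+g/\Delta|\notin[\delta,1/\delta])\le\beta/5$. Then $|B_\delta|\le\beta N/4$ w.h.p.

As $\lambda$ ranges over $\re\lambda\ge0$, the functions $a\mapsto a/(a+\alpha\lambda)$ on $[\delta/u,1/(\delta u)]$ form a totally bounded family in the uniform norm. Fix a finite $\varepsilon/(2C_1)$-net. By a union bound, w.h.p.\ all the events above hold for every $|B|\le\beta N$ and every net point.

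\emph{Step 4: conclusion.} Take $B\supseteq B_\delta$, $\lambda$ and $v$ as in the statement, and let $f=(Lv+\lambda v/\hat x)_R$. For the exact value of $\lambda$, we have $v_R-Qv=\alpha\Gamma f$. Replacing $Q$ by the operator at a nearest net point gives
\[
(I-Q)v=v_B+v_X+e,\qquad\|e\|\le\|f\|+\varepsilon\|v\|/C_1.
\]
The vector $v'=\sum_{j\le J'}Q^jv_B$ satisfies \eqref{eq:cone}, and
\[
\|v-v'\|\le2\varepsilon\|v\|+C_1\big(\|f\|+\|v_X\|\big).
\]
For small $\varepsilon$, it follows that
\[
\re\ip v{Lv}\ge\tfrac12\kappa_0\|v\|^2-C\|f\|^2-C\|v_X\|^2.
\]
Finally, $\re\ip{v_R}{Lv}\le\|v\|\|f\|$ because $\re\lambda\ge0$, and $|\ip{v_X}{Lv}|\le\ell\|v_X\|\|v\|$. Subtracting these two terms gives \eqref{eq:freq} with $\kappa=\kappa_0/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Work on the event of Proposition~\ref{prop:freq}, with $\hat h=[h^{k_0}]$. The constants below do not depend on $k_0$, which is fixed last.

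\emph{Step 1: existence.} Let $G(h)=Lh_+/u-h_-$. If $G(h^\star)=1$, then $x^\star=h^\star_+/u$ is an equilibrium with $n^\star=h^\star_-$.

Take $h,h'$ in the closed ball of radius $r_0=\delta\sqrt\beta/2$ about $\hat h$. Let $B$ consist of $B_\delta$ and the coordinates where $h$ or $h'$ differs from $\hat h$ by at least $\delta$. Then $|B|\le\beta N$. Put
\[
v=(h_+-h'_+)/u,\qquad\nu=h_--h'_-,\qquad f=G(h)-G(h').
\]
We have $Lv=\nu+f$, $v_X=0$, $\nu_R=0$, and $v_i\nu_i\le0$ for all $i$. Inequality \eqref{eq:freq} with $\lambda=0$ gives $\kappa\|v\|^2\le\|v\|\|f\|+C\|f\|^2$. Since $h-h'=uv-Lv+f$, we obtain
\begin{equation}\label{eq:inverse}
\|h-h'\|\le C_2\|G(h)-G(h')\|.
\end{equation}
By invariance of domain, the image of the open ball is open. By \eqref{eq:inverse}, the image of its boundary is at distance at least $r_0/C_2$ from $G(\hat h)$. So the image contains the open ball of radius $r_0/C_2$ about $G(\hat h)$.

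Lemmas~\ref{lem:transfer} and~\ref{lem:fixed}, together with $\mathcal U(\bar x)=-\bar h_-$, give $\|G([h^k])-1\|\le C(\phi/w_2)^{k/2}$ w.h.p.\ for each $k$. For large $k_0$, there is thus a unique $h^\star$ in the ball with $G(h^\star)=1$. Moreover, $[h^k]$ lies in the ball w.h.p.\ for each $k\ge k_0$. By \eqref{eq:inverse},
\begin{equation}\label{eq:close}
\|h^\star-[h^k]\|\le C(\phi/w_2)^{k/2}\quad\text{w.h.p., for each }k\ge k_0.
\end{equation}
The coordinates of $[h^k]$ are independent $\mathcal N(1,\Delta^{-2})$ variables, and this law has no atom at zero. This proves (i).

The construction of $x^\star$ does not involve $x(0)$. The bound \eqref{eq:close} remains valid if other functions are adjoined to the model after $y^{k_0+1}$.

\emph{Step 2: dissipation while few species have moved.} Let $d=x-x^\star$ and $V(t)=D(x^\star,x(t))$. Take a small $\varepsilon_1<\min(1,\delta/2)$. The constants $C$ below do not depend on it. Define
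\[
B_0=B_\delta\cup\{i:|h_i^\star-\hat h_i|>\varepsilon_1\},\qquad
B(t)=B_0\cup\Big\{i:\max_{t'\le t}|d_i(t')|>\varepsilon_1\Big\}.
\]
Once $\varepsilon_1$ is fixed, \eqref{eq:close} lets us choose $k_0$ so that $|B_0|\le\beta N/2$.

Suppose that the solution exists on $[0,t]$ and that $B=B(t)$ has at most $\beta N$ elements. We claim that
\begin{equation}\label{eq:diss}
\int_0^t\|d\|^2\le CV(0).
\end{equation}
For $i\in R$, we have $n_i^\star=0$ and $|x_i/\hat x_i-1|\le C\varepsilon_1$ on $[0,t]$. For $i\in X$, we have $n_i^\star\ge\delta/2$ and $d_i=x_i\le\varepsilon_1$. Hence
\begin{equation}\label{eq:split}
\|(\dot d/\hat x+Ld)_R\|\le C\varepsilon_1\|d\|,\qquad\ip{n^\star}x\ge\frac{\delta}{2\varepsilon_1}\|d_X\|^2.
\end{equation}
Also, $\|d_R(0)\|^2\le CV(0)$ by \eqref{eq:kl}.

Extend $d$ from $[0,t]$ to a signal $v$ on $\mathbb R$, supported on the coordinates $R$ outside $[0,t]$. Set $v=0$ before time $-1$, and interpolate linearly to $d_R(0)$ on $[-1,0]$. After time $t$, continue from $d_R(t)$ by $\dot v_R=-(\hat xLv)_R$. Applying \eqref{eq:freq} to an eigenvector shows that this linear system has no eigenvalue with nonnegative real part. Thus $v$ decays exponentially, and $v_R$ has a square-integrable derivative.

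Apply \eqref{eq:freq} with $\lambda=\mathrm i\omega$ to the Fourier transform of $v$ at each frequency $\omega$. Parseval's identity and \eqref{eq:split} give
\[
\kappa\int_0^t\|d\|^2\le\int_0^t\ip{d_B}{Ld}+CV(0)+C\int_0^t\big(\varepsilon_1^2\|d\|^2+\|d_X\|^2\big).
\]
Summing \eqref{eq:lyap} over $B\cup X$ and integrating gives
\[
\int_0^t\ip{d_B}{Ld}\le V(0)+\int_0^t\Big(\ell\|d_X\|\|d\|-\frac\delta{2\varepsilon_1}\|d_X\|^2\Big).
\]
For a small enough constant $\varepsilon_1$, these two inequalities imply \eqref{eq:diss}.

\emph{Step 3: few species ever move.} For $i\notin B_0$, as long as $|d_i|\le\varepsilon_1$, we have $x_i\le C$ and $\frac{\mathrm d}{\mathrm dt}d_i^2\le C|d_i||(Ld)_i|$. If $|d_i|$ has been at least $\varepsilon_1$ by time $t$, then
\[
\varepsilon_1^2\le\min(d_i(0)^2,1)+C\int_0^t|d_i||(Ld)_i|.
\]
By \eqref{eq:kl} and \eqref{eq:diss}, the number of such indices is at most $CNV(0)/\varepsilon_1^2$. Choose $v_0$ so that this is at most $\beta N/2$.

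Consider the set of times in the interval of existence at which $|B(t)|\le\beta N$. The count shows that it contains $0$. It is closed, since $B(t)=\bigcup_{t'<t}B(t')$ for $t>0$. It is open, since the count includes the indices that have only touched $\varepsilon_1$. Hence \eqref{eq:diss} holds throughout the interval of existence.

By \eqref{eq:lyap}, $V(t)\le V(0)+\ell\int_0^t\|d\|^2\le CV(0)$. So the solution is bounded and exists for all time. The function $\|d\|^2$ is integrable and uniformly continuous, and therefore tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hypotheses give $\eta>0$. Keep the notation $d$ and $V$. W.h.p.\ $\|x^\star\|\le2/(\sigma\Delta)$, so $V(0)\le C_0$ for some $C_0=C_0(\sigma,\gamma,\Lambda)$. By \eqref{eq:kl}, we can fix $M>\Lambda$ such that $V\le C_0+1$ implies $m(x)<M$.

Let $T>1$ and $\varepsilon>0$. Start with the model that defines $x^\star$, adjoin the functions $x_j$ of Proposition~\ref{prop:track}, and then adjoin the remaining iterates $y^k$. Put
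\[
F(x)=\ip{x-x^\star}{U(x)}+\eta\|x-x^\star\|^2.
\]
Proposition~\ref{prop:key}, Lemma~\ref{lem:transfer} and \eqref{eq:close} with $k$ large show that w.h.p.\ $F([x_j])\le\varepsilon$ for all $j\le K$. Moreover,
\[
|F(x)-F(x')|\le C\|x-x'\|\big(1+\|x'\|+\|x-x'\|\big),
\]
and the bound on $\|x_j\|$ does not depend on $\varepsilon$. For small $\varepsilon$, Proposition~\ref{prop:track} and \eqref{eq:lyap} therefore give, w.h.p.,
\begin{equation}\label{eq:phase1}
V(t)+\eta\int_0^t\|d\|^2\le C_0+1\qquad(t\le T_M).
\end{equation}
By the choice of $M$, we have $T_M=T$.

By \eqref{eq:phase1}, some $t_1\in[1,T]$ satisfies $t_1\|d(t_1)\|^2\le(C_0+1)/(\eta\log T)$. On the coordinates where $x^\star>0$, we have $\frac{\mathrm d}{\mathrm dt}\log x=-Ld$. Hence
\[
\|\mathbf 1_{x^\star>0}\log x(t_1)\|\le\log\Lambda+\ell\sqrt{t_1(C_0+1)/\eta}.
\]
The last bound in \eqref{eq:kl} now gives
\[
V(t_1)\le C\sqrt{t_1}\,\|d(t_1)\|\le\frac{C'}{\sqrt{\log T}},
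\]
where $C'$ does not depend on $T$. Fix $T$ so that the right side is at most $v_0$. Theorem~\ref{thm:local}(ii) holds simultaneously for all starting points, so it applies to $x(t_1)$. Together with \eqref{eq:phase1}, it gives all three conclusions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
At $\Delta=0$, we have $\sigma(\phi+\gamma w_2)/\sqrt{w_2}=\sigma/\sigma_c>1$. Fix $\Delta>0$ for which this quantity is still at least $1$, and take $y$ from Lemma~\ref{lem:fixed}. Since $Wy\le\sqrt{w_2}\,y$ and $\gamma\le0$, every nonnegative $x\in\cH$ satisfies
\[
\ip y{\cA x}=\frac{\sigma\phi}{\sqrt{w_2}}\ip yx+\gamma\sigma\ip{Wy}x\ge\ip yx.
\]
Thus $\ip y{\mathcal U(x)}\ge\E y=w_1/\sqrt{w_2}>0$.

Given $T$, apply Proposition~\ref{prop:track} with small $\varepsilon$, and Lemma~\ref{lem:transfer} with large $k$. Since $\frac{\mathrm d}{\mathrm dt}\log x=U(x)$, w.h.p.
\[
\ip{[y^k]}{\log x(T_M)-\log x(0)}\ge T_M\,\E y-1.
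\]
We have $[y^k]\ge0$, $\|[y^k]\|\le2$ w.h.p., and $\log x\le2\sqrt x$. So the left side is at most $4\sqrt M+2\log\Lambda$. For large $T$, this forces $T_M<T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For any $\mu$, put $m=m(x)$ and $p=x/m$, and change time by $\mathrm d\tau=m\,\mathrm dt$. The system in (ii) becomes
\[
\frac{\mathrm dp}{\mathrm d\tau}=p\big(-Lp+\ip p{Lp}\big),\qquad
\frac{\mathrm dm}{\mathrm d\tau}=1-\big(\mu+\ip p{Lp}\big)m.
\]
The first equation does not involve $\mu$. For $\mu=0$, Theorem~\ref{thm:main} gives $x(t)\to x^\star\ne0$. Hence $\tau\to\infty$, and (i) follows.

Since $\ip{x^\star}{U(x^\star)}=0$, we have $\ip p{Lp}\to1/m(x^\star)$. Also, $m(x^\star)\to\bar m$ in probability. The second equation is linear and has a positive solution for all $\tau\ge0$.

If $\mu+1/m(x^\star)>0$, then $m$ converges to the reciprocal of this number, and $t=\int\mathrm d\tau/m\to\infty$. If $\mu+1/m(x^\star)<0$, then $m$ grows exponentially in $\tau$, and $t$ tends to a finite limit.
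\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Survey} I.~Akjouj, M.~Barbier, M.~Clenet, W.~Hachem, M.~Ma\"ida, F.~Massol, J.~Najim and V.~C.~Tran, Complex systems in ecology: a guided tour with large Lotka--Volterra models and random matrices, \emph{Proc. R. Soc. A} 480 (2024).
\bibitem{AHMN} I.~Akjouj, W.~Hachem, M.~Ma\"ida and J.~Najim, Equilibria of large random Lotka--Volterra systems with vanishing species: a mathematical approach, \emph{J. Math. Biol.} 89 (2024).
\bibitem{BM} M.~Bayati and A.~Montanari, The dynamics of message passing on dense graphs, with applications to compressed sensing, \emph{IEEE Trans. Inform. Theory} 57 (2011).
\bibitem{Bolthausen} E.~Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model, \emph{Comm. Math. Phys.} 325 (2014).
\bibitem{Bunin} G.~Bunin, Ecological communities with Lotka--Volterra dynamics, \emph{Phys. Rev. E} 95 (2017).
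\bibitem{Celentano} M.~Celentano, Sudakov--Fernique post-AMP, and a new proof of the local convexity of the TAP free energy, \emph{Ann. Probab.} 52 (2024).
\bibitem{CCM} M.~Celentano, C.~Cheng and A.~Montanari, The high-dimensional asymptotics of first order methods with random data, preprint (2021).
\bibitem{CEN} M.~Clenet, H.~El Ferchichi and J.~Najim, Equilibrium in a large Lotka--Volterra system with pairwise correlated interactions, \emph{Stochastic Process. Appl.} 153 (2022).
\bibitem{CMN} M.~Clenet, F.~Massol and J.~Najim, Equilibrium and surviving species in a large Lotka--Volterra system of differential equations, \emph{J. Math. Biol.} 87 (2023).
\bibitem{Galla} T.~Galla, Dynamically evolved community size and stability of random Lotka--Volterra ecosystems, \emph{EPL} 123 (2018).
\bibitem{GP} B.~Gao and L.~Pavel, Continuous-time convergence rates in potential and monotone games, arXiv:2011.10682 (2020).
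\bibitem{Goh} B.~S.~Goh, Global stability in many-species systems, \emph{Amer. Natur.} 111 (1977).
\bibitem{GHN} M.-Y.~Gueddari, W.~Hachem and J.~Najim, Elliptic approximate message passing and an application to theoretical ecology, preprint (2024).
\bibitem{May} R.~M.~May, Will a large complex system be stable?, \emph{Nature} 238 (1972).
\bibitem{MR} A.~Megretski and A.~Rantzer, System analysis via integral quadratic constraints, \emph{IEEE Trans. Automat. Control} 42 (1997).
\bibitem{OD} M.~Opper and S.~Diederich, Phase transition and $1/f$ noise in a game dynamical model, \emph{Phys. Rev. Lett.} 69 (1992).
\bibitem{Ros} V.~Ros, F.~Roy, G.~Biroli, G.~Bunin and A.~M.~Turner, Generalized Lotka--Volterra equations with random, nonreciprocal interactions: the typical number of equilibria, \emph{Phys. Rev. Lett.} 130 (2023).
\bibitem{TA} Y.~Takeuchi and N.~Adachi, The existence of globally stable equilibria of ecosystems of the generalized Volterra type, \emph{J. Math. Biol.} 10 (1980).
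\bibitem{Versh} R.~Vershynin, Introduction to the non-asymptotic analysis of random matrices, in \emph{Compressed Sensing}, Cambridge University Press, 2012.
\end{thebibliography}

\end{document}
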